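\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,esint}
\usepackage[utf8]{inputenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ep}{\varepsilon}
\newcommand{\der}{\partial}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Xr}{X_{\mathrm{rect}}}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sobolev vector fields and rectifiability]{On Sobolev vector fields and rectifiability in metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

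\begin{abstract}
We prove that a doubling metric measure space with a Poincar\'e inequality is rectifiable exactly where the commutators of vector fields with the heat semigroup are negligible at small scales. Elsewhere their size is bounded below by a structural constant. Hence the Sobolev vector fields of the Ambrosio--Trevisan theory can span the tangent bundle only on rectifiable sets. We also show that $k$ independent such fields force a factor $\R^k$ in the tangent cones. Rectifiability follows as well from a Bakry--\'Emery gradient estimate with constant close to one, or from the existence of enough Lusin--Lipschitz flows. Finally, we show that in a Carnot group all Sobolev vector fields in this sense take values in the center.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The DiPerna--Lions theory \cite{DL} of flows of Sobolev vector fields was extended to metric measure spaces by Ambrosio and Trevisan \cite{AT}. Their hypotheses involve only a Dirichlet form and its semigroup, so they make sense on Carnot groups and on many other spaces that are far from Euclidean at every scale. Magnani and Trevisan \cite{MT} asked how much of the Cauchy--Lipschitz theory survives in sub-Riemannian geometry. They found a Lipschitz horizontal vector field without uniqueness, and they observed that the abstract Sobolev condition of \cite{AT} seems more restrictive than Sobolev regularity of the coefficients. Behind this observation lies a general question: which spaces carry enough vector fields for such a theory?

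We study this question on doubling spaces with a Poincar\'e inequality, briefly \emph{PI spaces}, and we show that such a space must be rectifiable. The relevant object is the commutator
\begin{equation}\label{eq:comm}
\cC^b_tf=b(P_tf)-P_t(bf)
\end{equation}
of a vector field $b$ with the heat semigroup $P_t$. If $b$ and its divergence are bounded, then $\cC_t^b$ has norm $O(t^{-1/2})$ on $L^2$, whatever the space. The method of DiPerna and Lions rests on the much better bound $O(1)$ for Sobolev fields. In the Heisenberg group even the left invariant horizontal fields fail to commute with the sub-Laplacian, and by dilation their commutators have the worst order at all scales.

In Section~\ref{sec:defect} we measure the part of \eqref{eq:comm} of order $t^{-1/2}$ by a seminorm $\kappa_x$ on the Cheeger tangent space at $x$. Our main result, Theorem~\ref{thm:main}, is the following dichotomy.

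\smallskip
\emph{At almost every point of the rectifiable part of a PI space, $\kappa_x$ vanishes. At almost every other point, it has norm at least $\ep_0>0$, where $\ep_0$ depends only on the structural constants.}
\smallskip

Sobolev vector fields in the sense of \cite{AT} take values in the kernel of $\kappa_x$, so a set on which they span the tangent bundle is rectifiable (Corollary~\ref{cor:sobolev}). When they span only a subspace of dimension $k$, all tangent cones split off a bi-Lipschitz factor $\R^k$ (Theorem~\ref{thm:split}). The dichotomy also gives a gap theorem for gradient estimates: a PI space on which
\[
|\nabla P_tf|^2\le(1+\delta_0)P_t|\nabla f|^2\quad\text{for small $t$}
\]
is rectifiable, where $\delta_0>0$ is structural (Corollary~\ref{cor:BE}).

The obstruction is not tied to the heat semigroup. In Theorem~\ref{thm:flows} we show that, however the vector fields are chosen, their flows can satisfy a Cauchy--Lipschitz stability estimate in all directions only on rectifiable sets. This remains true if the estimate is required only in the Lusin sense of \cite{CDL}. These results concern the estimates on which the theory is built. They do not assert that flows fail to be unique.

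The idea of the proof is simple. In $\R^n$ the heat semigroup satisfies the Galilean identity $P_t(x_if)-x_iP_tf=2t\,\der_iP_tf$. Where $\kappa_x$ is small, this identity holds approximately with a Cheeger chart $\pi$ in place of the coordinates. It then forces the heat flow of a bump function to decay like $e^{-|\pi|^2/4t}$, up to lower order factors. Since that flow has Gaussian decay in the distance, $|\pi|$ must control the distance.

Let us compare with earlier work. Rectifiability is known for Ricci limit spaces \cite{CC}, for $\mathsf{RCD}(K,N)$ spaces \cite{MN}, and for limits of manifolds under Kato and Dynkin bounds on the Ricci curvature \cite{CMT2,CMT3}. Those proofs rely on a Bochner inequality with a dimension bound and on the splitting theorem. We use neither, and our condition is necessary as well as sufficient. In particular, Corollary~\ref{cor:BE} contains the rectifiability theorem of Mondino and Naber. It also extends to all unrectifiable PI spaces the fact, due to Driver and Melcher \cite{DM} for the Heisenberg group, that the constant in the gradient estimate stays away from one. Characterizations of rectifiability by densities, Alberti representations and tangents are in \cite{BL,Bate}. In \cite{CR} the splitting of tangents of a differentiability space is an assumption, whereas here it is a conclusion. Bru\`e and Semola \cite{BS} derived the regularity of Sobolev flows from curvature bounds and used it to prove constancy of the dimension.

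Returning to the setting of \cite{MT}, well-posedness has recently been proved for Sobolev contact vector fields in Carnot groups \cite{ASVV,SVV}. The authors of \cite{ASVV} remark that the framework of \cite{AT} admits only horizontal fields, while its key estimate seems to need non-horizontal ones. Section~\ref{sec:carnot} confirms this: in a Heisenberg group, the only Sobolev vector field in the sense of \cite{AT} is zero.

\section{Notation and basic facts}\label{sec:basic}

\subsection{PI spaces and charts}
Throughout, $(X,d)$ is a complete geodesic space with more than one point, and $m$ is a Borel measure that is finite and positive on balls. We assume that there are $C_0\ge1$ and $p\in[1,2)$ such that, for all balls $B=B(x,r)$ with $r\le1$ and all Lipschitz functions $f$,
\begin{equation}\label{eq:PI}
m(B(x,2r))\le C_0\,m(B),\qquad \fint_B|f-f_B|\,dm\le C_0r\Big(\fint_B(\lip f)^p\,dm\Big)^{1/p}.
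\end{equation}
Here $f_B$ is the average of $f$ and $\lip f(x)=\limsup_{y\to x}|f(y)-f(x)|/d(y,x)$. After a bi-Lipschitz change of distance, every complete doubling space with a weak $(1,2)$-Poincar\'e inequality is of this form \cite{KZ,HKST}.

By Cheeger's theorem \cite{Ch}, almost all of $X$ is partitioned into countably many charts $(U,\varphi)$. Each $\varphi:X\to\R^n$ is Lipschitz, $n\ge1$ is bounded in terms of the constants above, and every Lipschitz $f$ has at a.e.\ $x\in U$ a unique differential:
\[
f(y)-f(x)=df(x)\cdot(\varphi(y)-\varphi(x))+o(d(y,x)).
\]
We fix any measurable scalar product on the cotangent spaces such that $C_0^{-1}\lip f\le|df|\le C_0\lip f$ a.e. One exists after enlarging $C_0$, and on an infinitesimally Hilbertian space we take $|df|=\lip f$. It identifies $df(x)$ with a vector $\nabla f(x)$ of the tangent space $T_xX$. A \emph{vector field} is a measurable section $b$ of $TX$ with $|b|\in L^2_{\rm loc}$, and we write $bf=\ang{b,\nabla f}$.

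Constants that depend only on $C_0$ and $p$ are called \emph{structural} and denoted by $C$. Further dependence is indicated by subscripts.

We may assume that each $\varphi$ is $C$-Lipschitz with compact support, and that the matrix $G=(\ang{\nabla\varphi_i,\nabla\varphi_j})$ satisfies $\frac12\le G\le2$ on $U$. Indeed, almost all of a chart splits into countably many small pieces, on each of which $A\varphi$ has such a Gram matrix and is $C$-Lipschitz, for some rational matrix $A$. We extend $A\varphi$ from the piece and cut it off. At density points of the piece this changes $A\varphi$ only by $o(d)$ and an additive constant.

A Borel set is \emph{rectifiable} if it is covered, up to a null set, by countably many sets that are bi-Lipschitz equivalent to subsets of Euclidean spaces. We denote by $\Xr$ the largest rectifiable set, which is defined up to null sets.

\subsection{The heat semigroup}
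The Dirichlet form $\cE(f,g)=\int\ang{\nabla f,\nabla g}\,dm$ on $W^{1,2}(X)$ has a generator $\Delta$ and a semigroup $P_t$, with $P_t1=1$. Its kernel is symmetric and locally H\"older continuous, with scale invariant structural bounds, and for $t\le1$ it satisfies
\begin{equation}\label{eq:gauss}
\frac{e^{-Cd(x,y)^2/t}}{C\,m(B(x,\sqrt t))}\le p_t(x,y)\le\frac{C\,e^{-d(x,y)^2/Ct}}{m(B(x,\sqrt t))},
\end{equation}
see \cite{St} and \cite[Section 1.3]{CMT1}. We also use Davies' inequality $\|e^\psi P_tf\|_2\le e^{C\lambda^2t}\|e^\psi f\|_2$, valid for bounded $\lambda$-Lipschitz $\psi$.

\subsection{Blow-ups}\label{sec:blowup}
Given $x\in X$ and small $r>0$, let $X_r=(X,\,d/r,\,m/m(B(x,r)))$. When we work in $X_r$, all distances, norms, gradients and semigroups refer to this space. Thus its $P_t$ is the original $P_{r^2t}$. We let $\rho$ be the distance from $x$ in $X_r$ and put $B_R=\{\rho<R\}$. For $R\ge1$ we have $m(B_R)\le Ce^{CR}$, and $m(B_R)\le CR^C$ if $R\le1/r$. We fix a structural $a>0$ with $\int e^{-a\rho}\,dm\le C$, and set
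\[
\|\phi\|_*=\|e^{a\rho}\phi\|_2+\|e^{a\rho}\nabla\phi\|_2.
\]
If $f\in L^2$ is supported in $B_S$, then for $\lambda\ge0$ and $0<s\le t$,
\begin{equation}\label{eq:weighted}
\|e^{\lambda\rho}P_sf\|_2+\sqrt s\,\|e^{\lambda\rho}\nabla P_sf\|_2\le C_{\lambda,S,t}\|f\|_2 .
\end{equation}
The first term is bounded by Davies' inequality. For the second, let $u=P_sf$ and let $\psi$ be a truncation of $\lambda\rho$. Integration by parts gives
\[
\|e^\psi\nabla u\|_2^2\le2\|e^{2\psi}u\|_2\|\Delta u\|_2+C\lambda^2\|e^\psi u\|_2^2,
\]
and $\|\Delta u\|_2\le\|f\|_2/s$.

For $x$ in a chart $(U,\varphi)$ and an orthogonal matrix $O$ independent of $r$, we define on $X_r$
\[
\pi=OG(x)^{-1/2}\,\frac{\varphi-\varphi(x)}r,\qquad e_i=\nabla\pi_i,\qquad\der_if=\ang{e_i,\nabla f}.
\]
The map $\pi$ is bounded and $C$-Lipschitz, and $\pi(x)=0$. The fields $e_i$ are constant linear combinations of the original $\nabla\varphi_j$. They do not depend on $r$, and they are orthonormal at $x$. Part (b) of the next lemma is a form of Cheeger's asymptotic harmonicity \cite[Section 3]{Ch}.

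\begin{Lem}\label{lem:good}
For a.e.\ $x\in U$ the following hold in $X_r$ as $r\to0$.
\begin{enumerate}
\item[(a)] For every $R$, $m(B_R\setminus U)\to0$ and $\ang{e_i,e_j}\to\delta_{ij}$ in $L^1(B_R)$.
\item[(b)] $|\int\der_i\phi\,dm|\le o(1)\|\phi\|_*$, uniformly in $\phi\in W^{1,2}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (a) holds at Lebesgue points of $1_U$ and $G$. For (b), fix $j$ and choose $u_l\in D(\Delta)$ with $\nabla u_l\to\nabla\varphi_j$ a.e. Let $x$ be a point of convergence and a Lebesgue point of all the functions $g_l=|\nabla(u_l-\varphi_j)|^2$ and $h_l=|\Delta u_l|^2$, computed in $X$. If $\phi$ is supported in $B_R$, then in $X_r$
\[
\Big|\int\ang{\nabla(\varphi_j/r),\nabla\phi}\,dm\Big|\le\|g_l\|_{L^1(B_R)}^{1/2}\|\nabla\phi\|_2+r\|h_l\|_{L^1(B_R)}^{1/2}\|\phi\|_2 .
\]
Letting $r\to0$ and then $l\to\infty$ proves (b) for such $\phi$. A general $\phi$ is cut off at radius $R$, with an error at most $Ce^{-aR/2}\|\phi\|_*$.
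\end{proof}

We call such points $x$ \emph{good}.

\section{Commutators of vector fields}

In this section we define the seminorm $\kappa_x$, show that it annihilates Sobolev vector fields, and prove the approximate Galilean identity.

\subsection{The commutator defect}\label{sec:defect}
For a vector field $b$, let
\[
\kappa_b(x,r,t)=\sup_f\fint_{B(x,r)}|\cC^b_tf|\,dm,
\]
where $f$ runs over the $1$-Lipschitz functions with compact support in $B(x,r)$.

\begin{Def}
The \emph{defect} of $b$ at $x$ is
\[
\kappa_b(x)=\sup_{0<\tau\le1}\ \limsup_{r\to0}\ \kappa_b(x,r,\tau r^2).
\]
\end{Def}

By the spectral theorem, $\|P_t\|\le1$ and $\|P_t-P_{t'}\|\le|\log(t/t')|$, both in the $L^2$ norm and in the energy seminorm. Writing $\beta^2=\fint_{B(x,r)}|b|^2\,dm$, we obtain
\begin{equation}\label{eq:trivial}
\kappa_b(x,r,t)\le C\beta,\qquad|\kappa_b(x,r,t)-\kappa_b(x,r,t')|\le C\beta\,|\log(t/t')|.
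\end{equation}
In particular $\kappa_b\le C|b|$ a.e. Moreover $\kappa_b(x)$ is measurable in $x$ and is a seminorm in $b$. For $x$ in a chart we define a seminorm on $T_xX$ by
\[
\kappa_x(\xi\cdot\nabla\varphi(x))=\kappa_{\xi\cdot\nabla\varphi}(x),\qquad\xi\in\R^n.
\]
Since $|\kappa_b-\kappa_{\xi\cdot\nabla\varphi}|\le C|b-\xi\cdot\nabla\varphi|$ a.e.\ for all rational $\xi$, we have
\[
\kappa_b(x)=\kappa_x(b(x))\quad\text{for a.e.\ $x$.}
\]
So the defect depends only on the values of $b$, and not on its regularity. We denote by $E_x$ the kernel of $\kappa_x$, and by $\|\kappa_x\|$ its maximum on unit vectors.

\subsection{Sobolev vector fields}
We recall the assumptions of \cite[Section 5]{AT}. Let $q\in(1,\infty]$ and $\alpha,\beta\in(1,\infty)$ satisfy $q^{-1}+\alpha^{-1}+\beta^{-1}=1$. Assume that $\|\nabla P_tf\|_\gamma\le ct^{-1/2}\|f\|_\gamma$ for $t<1$ and $\gamma\in\{\alpha,\beta\}$, which is automatic when $\alpha=\beta=2$. We call a vector field $b$ \emph{Sobolev} if, for some such exponents, $|b|$ and $\dv b$ belong to $L^q+L^\infty$ and
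\[
\Big|\int\big(bf\,\Delta g+bg\,\Delta f-\ang{\nabla f,\nabla g}\dv b\big)\,dm\Big|\le c\|\nabla f\|_\alpha\|\nabla g\|_\beta .
\]
Here $f,g\in D(\Delta)$ are arbitrary subject to $f,|\nabla f|,\Delta f\in L^\alpha$ and $g,|\nabla g|,\Delta g\in L^\beta$. In $\R^n$ this is an $L^q$ bound on the symmetric derivative of $b$.

For a Sobolev vector field, the commutator estimate of \cite[Section 5]{AT} states that
\[
\|\dv((P_tf)b)-P_t\dv(fb)\|_{L^{\beta'}+L^2}\le c\|f\|_{L^\alpha\cap L^2}\quad\text{for $t\in(0,1)$.}
\]
The function on the left is $\cC^b_tf+(\dv b)P_tf-P_t(f\dv b)$. Hence $b$ satisfies the hypothesis of the next proposition with $\theta=0$.

\begin{Pro}\label{pro:DL}
Let $b$ be a vector field and let $\theta<1/2$. Assume that for every ball $B$ there is $c_B$ such that
\begin{equation}\label{eq:DL}
\|\cC^b_tf\|_{L^1(B)}\le c_B\,t^{-\theta}\|f\|_\infty
\end{equation}
for all $t\in(0,1)$ and all Lipschitz $f$ supported in $B$. Then $b(x)\in E_x$ for a.e.\ $x$.
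\end{Pro}

\begin{proof}
Fix a ball $B'$, a concentric larger ball $B$, and $\tau\in(0,1]$. Let $r$ be small and $t=\tau r^2$. Take a maximal $r$-separated set $\{x_l\}$ in $B'$. The balls $B^l=B(x_l,2r)$ have bounded overlap, and $\kappa_b(y,r,t)\le C\kappa_b(x_l,2r,t)$ for $y\in B(x_l,r)$.

Let $f_l$ be $1$-Lipschitz and supported in $B^l$, so that $|f_l|\le4r$. If $\epsilon_l$ are independent random signs, then $\max_l|\cC^b_tf_l|\le\mathbb E\,|\sum_l\epsilon_l\,\cC^b_tf_l|$ pointwise, and $\|\sum_l\epsilon_lf_l\|_\infty\le Cr$. Therefore
\[
\sum_l\int_{B^l}|\cC_t^bf_l|\,dm\le C\,\mathbb E\,\Big\|\cC_t^b\sum_l\epsilon_lf_l\Big\|_{L^1(B)}\le Cc_B\,r\,t^{-\theta}.
\]
Taking the supremum over the $f_l$ gives
\[
\int_{B'}\kappa_b(y,r,\tau r^2)\,dm(y)\le Cc_B\tau^{-\theta}r^{1-2\theta}.
\]
This is summable over $r=2^{-j}$. So for a.e.\ $y$ we have $\kappa_b(y,2^{-j},\tau4^{-j})\to0$ for all rational $\tau$, and by \eqref{eq:trivial} locally uniformly in $\tau\in(0,1]$. Since $\kappa_b(y,r,t)\le C\kappa_b(y,2^{-j},t)$ for $2^{-j-1}\le r\le2^{-j}$, we conclude that $\kappa_b(y)=0$.
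\end{proof}

\subsection{The Galilean identity}
We now work in $X_r$, at a good point $x$. For fixed $t>0$ we put
\[
D_if=P_t(\pi_if)-\pi_iP_tf-2t\,\der_iP_tf .
\]
The proof of the next lemma uses the Bakry--\'Emery interpolation along the semigroup, as does the commutator estimate of \cite{AT}.

\begin{Lem}\label{lem:galilei}
Let $S\ge1$, and let $f=f_r$ be $S$-Lipschitz on $X_r$ and supported in $B_S$. Then $\|e^{\lambda\rho}D_if\|_2\le C_{\lambda,S,t}$ for all $\lambda\ge0$, and for every $M\ge S+\sqrt t$,
\begin{equation}\label{eq:galilei}
\limsup_{r\to0}\|D_if\|_1\le C_{S,t}\big(e^{CM}\kappa_x(e_i)+e^{-M}\big).
\end{equation}
In particular, if $e_i(x)\in E_x$, then $\|e^{\lambda\rho}D_if\|_1\to0$ for all $\lambda$.
\end{Lem}

\begin{proof}
The first bound follows from \eqref{eq:weighted} and $|\pi|\le C\rho$. In view of it, it suffices to prove \eqref{eq:galilei} for the norm of $L^1(B_R)$, with a constant independent of $R$.

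Let $g$ be supported in $B_R$ with $|g|\le1$. Write $g_s=P_sg$, $f_s=P_sf$ and $\cC_s=\cC^{e_i}_s$. For $0<s<t$,
\begin{align*}
\frac d{ds}\int\pi_ig_sf_{t-s}\,dm&=-\cE(g_s,\pi_if_{t-s})+\cE(\pi_ig_s,f_{t-s})\\
&=2\int g_s\,\der_if_{t-s}\,dm-\int\der_i(g_sf_{t-s})\,dm .
\end{align*}
Moreover,
\begin{align*}
\int g_s\,\der_if_{t-s}\,dm&=\int g_s\,\cC_{t-s}f\,dm+\int g\,P_t\der_if\,dm\\
&=\int g_s\,\cC_{t-s}f\,dm+\int g\,(\der_iP_tf-\cC_tf)\,dm.
\end{align*}
Integrating in $s$, we find
\begin{align*}
\int g\,D_if\,dm={}&2\int_0^t\!\!\int g_s\,\cC_{t-s}f\,dm\,ds-2t\int g\,\cC_tf\,dm\\
&-\int_0^t\!\!\int\der_i(g_sf_{t-s})\,dm\,ds.
\end{align*}
By \eqref{eq:weighted} and the boundedness of $f$ and $g$, we have
\[
\|g_sf_{t-s}\|_*\le C_{R,S,t}\big(s^{-1/2}+(t-s)^{-1/2}\big).
\]
So by Lemma~\ref{lem:good}(b) the last term tends to zero, uniformly in $g$. Thus
\[
\|D_if\|_{L^1(B_R)}\le2\int_0^t\|\cC_sf\|_1\,ds+2t\|\cC_tf\|_1+o(1).
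\]
On $B_M$ we use the definition of the defect, and outside $B_M$ we apply \eqref{eq:weighted} to $f$ and to $\der_if$. This gives
\[
\|\cC_sf\|_1\le S\,m(B_M)\,\kappa_{e_i}(x,Mr,sr^2)+C_{S,t}\,s^{-1/2}e^{-M}.
\]
Since $s\le M^2$ and $\kappa_{e_i}(x,\cdot,\cdot)\le C$, Fatou's lemma yields \eqref{eq:galilei}. The last assertion follows by letting $M\to\infty$ and using the weighted $L^2$ bound.
\end{proof}

\section{Rectifiability results}

\subsection{The dichotomy}

\begin{The}\label{thm:main}
There is a structural constant $\ep_0>0$ such that
\[
\kappa_x=0\ \text{ for a.e.\ }x\in\Xr,\qquad\|\kappa_x\|\ge\ep_0\ \text{ for a.e.\ }x\in X\setminus\Xr .
\]
\end{The}

We say that a countable family of vector fields \emph{spans} on a Borel set $A$ if its values span $T_xX$ for a.e.\ $x\in A$. Proposition~\ref{pro:DL} gives at once the following consequence.

\begin{Cor}\label{cor:sobolev}
If a family of Sobolev vector fields spans on $A$, then $A$ is rectifiable. The same holds for vector fields that satisfy \eqref{eq:DL} with some $\theta<1/2$.
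\end{Cor}

The two halves of the theorem are contained in the next two lemmas.

\begin{Lem}\label{lem:lower}
There is a structural $\ep_0>0$ such that, if $x\in U$ is good and $\|\kappa_x\|<\ep_0$, then
\[
\liminf_{y\to x}\frac{|\varphi(y)-\varphi(x)|}{d(y,x)}>0 .
\]
\end{Lem}

\begin{proof}
We work in $X_r$ with $t=1$, and we set
\[
f=(1-\rho)_+,\qquad u=P_1f,\qquad w=\log u+|\pi|^2/4 .
\]
By \eqref{eq:gauss},
\begin{equation}\label{eq:u}
C^{-1}e^{-C\rho^2}\le u\le Ce^{-\rho^2/C}.
\end{equation}
The definition of $D_i$ gives
\[
\der_iw=\frac{P_1(\pi_if)-D_if}{2u}+\frac12\sum_j\pi_j\big(\ang{e_i,e_j}-\delta_{ij}\big).
\]
Since $|\pi|\le C$ on the support of $f$, we have $|P_1(\pi_if)|\le Cu$. On $U$ the $e_i$ form a basis of the tangent space, with Gram matrix between $\frac14$ and $4$. Hence $|\nabla w|\le C\sum_i|\der_iw|$ on $U$. For $R\ge2$ it follows that
\[
|\nabla w|\le C+C_Rh\quad\text{on }B_{R+2},
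\]
where
\[
h=\sum_i|D_if|+\sum_{i,j}|\ang{e_i,e_j}-\delta_{ij}|+(1+|\nabla u|)1_{X\setminus U}.
\]
We have $\|h\|_{L^2(B_{R+2})}\le C_R$. By Lemmas~\ref{lem:good} and \ref{lem:galilei}, for every $M\ge3$,
\begin{equation}\label{eq:h}
\limsup_{r\to0}\|h\|_{L^1(B_{R+2})}\le C\big(e^{CM}\ep_0+e^{-M}\big).
\end{equation}

Suppose that $\rho(y)=R$ and $|\pi(y)|\le1$. Choose points on a geodesic from $x$ to $y$, at most $R+2$ in number, with consecutive distances at most one. The Poincar\'e inequality on the balls of radius $2$ around them gives
\[
|w_{B(y,1)}-w_{B_1}|\le CR+C_R\|h\|_{L^p(B_{R+2})}.
\]
On the other hand, \eqref{eq:u} gives $w\ge-C$ on $B_1$. It also gives $w\le C-R^2/C$ on $B(y,1)$, because $|\pi|\le C$ there. Therefore
\begin{equation}\label{eq:contra}
R^2\le CR+C_R\|h\|_{L^p(B_{R+2})}.
\end{equation}
Fix $R$ with $R^2>CR+1$. Since $p<2$, we can interpolate between \eqref{eq:h} and the $L^2$ bound. Choosing first $M$ large and then $\ep_0$ small, we make the last term of \eqref{eq:contra} less than one for all small $r$. All these choices are structural, and they contradict \eqref{eq:contra}.

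So for all small $r$, $\rho(y)=R$ implies $|\pi(y)|>1$. Taking $r=d(x,y)/R$ proves the lemma.
\end{proof}

\begin{Lem}\label{lem:converse}
For a.e.\ $x\in\Xr$ we have $\kappa_x=0$.
\end{Lem}

\begin{proof}
Let $\psi:X\to\R^N$ be Lipschitz, and bi-Lipschitz on a Borel set $A$. Let $x$ be a good point which is a density point of $A$ and a differentiability point of $\psi$. In $X_r$, every point of $B_R$ is within $o(1)$ of $A$. Hence, for some $L=L(x)$ and every $R$,
\begin{equation}\label{eq:almost}
d(y,y')\le L|\pi(y)-\pi(y')|+o(1)\quad\text{uniformly on }B_{2R}.
\end{equation}
Let $R=R(r)\to\infty$ so slowly that $2R\le1/r$, that \eqref{eq:almost} and Lemma~\ref{lem:good}(a) still hold on $B_{2R}$, and that $|\int\der_i\phi\,dm|\le o(1)\|\phi\|_{W^{1,2}}$ for $\phi$ supported in $B_{2R}$. Let $\chi$ be a $1$-Lipschitz cut-off function, equal to one on $B_R$ and supported in $B_{2R}$. Fix $\tau\in(0,1]$.

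\emph{Smooth functions of the chart.} For a Schwartz function $F$ on $\R^n$, put $JF=\chi\,F(\pi)$, and denote the partial derivatives of $F$ by $F_i$. The estimates below are uniform on bounded subsets of the Schwartz space.

On $B_{2R}$ we have $\rho\le L|\pi|+1$, and the volume grows polynomially. Thus $JF$ is bounded in $W^{1,2}$, and $F(\pi)\nabla\chi\to0$ in $L^2$. Consequently,
\begin{equation}\label{eq:J1}
\|\der_iJF-JF_i\|_2\to0 .
\end{equation}
Also $\cE(JF,\phi)=\sum_i\int JF_i\,\der_i\phi\,dm+o(1)\|\nabla\phi\|_2$. Writing $JF_i\,\der_i\phi=\der_i(\phi JF_i)-\phi\,\der_iJF_i$, we get
\begin{equation}\label{eq:J2}
\Big|\cE(JF,\phi)+\int\phi\,J(\Delta F)\,dm\Big|\le o(1)\|\phi\|_{W^{1,2}} .
\end{equation}
Let $F^s$ be the Euclidean heat flow of $F$, and let $h_s=P_sJF-JF^s$. This is bounded in $W^{1,2}$, so \eqref{eq:J2} gives, uniformly in $s\in(0,1]$,
\[
\frac12\frac d{ds}\|h_s\|_2^2=\int h_s\big(\Delta P_sJF-J(\Delta F^s)\big)\,dm=-\cE(h_s,h_s)+o(1).
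\]
Since $h_0=0$, it follows that $\|h_\tau\|_2\to0$. The second equality then shows that $\cE(h_\tau,h_\tau)\to0$. Using this for $F$ and $F_i$, together with \eqref{eq:J1}, we have up to errors that vanish in $L^2$,
\[
\der_iP_\tau JF\approx\der_iJF^\tau\approx JF_i^\tau\approx P_\tau JF_i\approx P_\tau\der_iJF .
\]
That is, $\|\cC^{e_i}_\tau JF\|_2\to0$.

\emph{General functions.} Let $f$ be $1$-Lipschitz and supported in $B_1$. Treating its positive and negative parts separately, we may assume $f\ge0$. The function
\[
z\mapsto\sup_{y\in B_1}\big(f(y)-L|z-\pi(y)|\big)_+
\]
is $L$-Lipschitz and is supported in a fixed ball of $\R^n$. By \eqref{eq:almost}, its composition with $\pi$ equals $f+o(1)$ on $B_{2R}$.

Given $\eta\in(0,1)$, mollification yields $F$, in a bounded subset of the Schwartz space depending on $\eta$, such that $v=f-JF$ satisfies $\|v\|_\infty\le\eta+o(1)$. Moreover $v$ is $S$-Lipschitz and supported in $B_S$, with $S$ independent of $\eta$, $r$ and $f$. We have $\|\der_iP_\tau v\|_2\le C_\tau\|v\|_2$. For $|g|\le1$ supported in $B_1$, we also have
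\[
\int g\,P_\tau\der_iv\,dm=\int\der_i(v\,P_\tau g)\,dm-\int v\,\der_iP_\tau g\,dm\le o(1)+C_\tau\|v\|_2 .
\]
Thus $\|\cC^{e_i}_\tau f\|_{L^1(B_1)}\le C_{S,\tau}\,\eta+o(1)$, uniformly in $f$. Since $\eta$ and $\tau$ are arbitrary, $\kappa_x(e_i)=0$ for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:lower}, almost all of $U\cap\{\|\kappa_x\|<\ep_0\}$ is covered by the sets
\[
A_l=\{x\in U:\ |\varphi(y)-\varphi(x)|\ge d(y,x)/l\ \text{ for all }y\in B(x,1/l)\}.
\]
The map $\varphi$ is bi-Lipschitz on every subset of $A_l$ of diameter less than $1/l$. So $\{\|\kappa_x\|<\ep_0\}$ is rectifiable. The other assertion is Lemma~\ref{lem:converse}.
\end{proof}

\begin{Rem}
The bi-Lipschitz maps obtained in the proof are restrictions of charts. By \cite{DMR}, $\varphi_\#(m|_U)$ is absolutely continuous with respect to Lebesgue measure. Hence on each piece $m$ is absolutely continuous with respect to $\mathcal H^n$, and we have rectifiability in the strong sense used for metric measure spaces.
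\end{Rem}

\subsection{Gradient estimates}

\begin{Cor}\label{cor:BE}
There is a structural $\delta_0>0$ with the following property. If $\delta\in[0,\delta_0]$ and
\begin{equation}\label{eq:BE}
|\nabla P_tf|^2\le(1+\delta)P_t|\nabla f|^2\quad\text{a.e.}
\end{equation}
for all compactly supported Lipschitz $f$ and all $t$ in some interval $(0,t_0)$, then $X$ is rectifiable.
\end{Cor}

\begin{proof}
By Theorem~\ref{thm:main}, it suffices to show that $\|\kappa_x\|\le C\sqrt\delta$ at good points, when $\delta\le1$. We work in $X_r$ with fixed $\tau\in(0,1]$. For small $r$, the symmetric bilinear form
\[
\cB(f,g)=(1+\delta)P_\tau\ang{\nabla f,\nabla g}-\ang{\nabla P_\tau f,\nabla P_\tau g}
\]
is nonnegative a.e. It may be applied to $\pi_i$, which has compact support up to an additive constant.

Let $h=P_\tau\pi_i-\pi_i$. By \eqref{eq:BE}, $|\nabla h|\le C$. For $g\in L^2$ supported in $B_2$, Lemma~\ref{lem:good}(b) and \eqref{eq:weighted} give
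\[
\int gh\,dm=-\int_0^\tau\!\!\int\der_iP_sg\,dm\,ds=o(1)\|g\|_2,
\]
so $h\to0$ in $L^2(B_2)$. Let $\chi$ be a Lipschitz cut-off function, equal to one on $B_1$ and supported in $B_2$. Then
\[
\int\chi\,\der_ih\,dm=\int\der_i(\chi h)\,dm-\int h\,\der_i\chi\,dm\to0.
\]
Both $|e_i|^2$ and $P_\tau|e_i|^2$ tend to one in $L^1(B_2)$. Integrating the identity
\[
\cB(\pi_i,\pi_i)+|\nabla h|^2=(1+\delta)P_\tau|e_i|^2-|e_i|^2-2\der_ih
\]
against $\chi$, we get
\[
\int_{B_1}\big(\cB(\pi_i,\pi_i)+|\nabla h|^2\big)\,dm\le C\delta+o(1).
\]

If $f$ is $1$-Lipschitz and supported in $B_1$, then $\cB(f,f)+|\nabla P_\tau f|^2\le C$, and
\[
\cC^{e_i}_\tau f=-\cB(\pi_i,f)+\delta P_\tau\der_if-\ang{\nabla h,\nabla P_\tau f}.
\]
The Cauchy--Schwarz inequality gives $\|\cC^{e_i}_\tau f\|_{L^1(B_1)}\le C\sqrt\delta+o(1)$, uniformly in $f$.
\end{proof}

An $\mathsf{RCD}(K,N)$ space satisfies \eqref{eq:PI} with $p=1$ \cite{Raj}, and it satisfies \eqref{eq:BE} with constant $e^{-2Kt}$ \cite{AGS}. So the corollary applies to it.

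\subsection{Splitting of tangent cones}
We next describe what happens when $E_x$ is a proper subspace. A \emph{tangent cone} at $x$ is a pointed measured Gromov--Hausdorff limit of $(X_r,x)$ along a sequence $r\to0$.

\begin{The}\label{thm:split}
Let $x$ be a good point and let $k=\dim E_x$. Every tangent cone $Y$ at $x$ carries a measure preserving action $\Phi$ of $\R^k$ such that
\[
d(\Phi_zy,\Phi_zy')\le Cd(y,y'),\qquad C^{-1}|z|\le d(y,\Phi_zy)\le C|z| .
\]
Moreover, $Y$ is bi-Lipschitz equivalent to $\R^k\times Z$ for a closed set $Z\subset Y$. In particular, all tangent cones have a factor $\R^j$ at almost every point where $j$ given Sobolev vector fields are linearly independent.
\end{The}

\begin{proof}
Choose $O$ so that $e_1(x),\dots,e_k(x)$ is a basis of $E_x$, and keep only the first $k$ components of $\pi$. For $z\in\R^k$, let $Q^z_t$ be the operator with kernel
\[
q^z_t(y,y')=p_t(y,y')\exp\Big(\frac{z\cdot(\pi(y')-\pi(y))}{2t}-\frac{|z|^2}{4t}\Big).
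\]
Its adjoint is $Q_t^{-z}$. In Euclidean space $q_t^z(y,y')=p_t(y+z,y')$, which is the Cameron--Martin formula. We shall use that formula to define the translations.

\emph{A composition law.} Let $f,g$ be uniformly Lipschitz on $X_r$, with uniformly bounded supports, and put $\tilde f=e^{z\cdot\pi/2t}f$. A direct computation gives
\[
\frac{\der}{\der z_i}Q^z_tf-\der_iQ_t^zf=\frac{e^{-|z|^2/4t-z\cdot\pi/2t}}{2t}\Big(D_i\tilde f+\sum_jz_j\big(\ang{e_i,e_j}-\delta_{ij}\big)P_t\tilde f\Big).
\]
By Lemmas~\ref{lem:good} and \ref{lem:galilei}, this tends to zero in $L^1$, boundedly for $z$ in compact sets. By \eqref{eq:gauss} and \eqref{eq:weighted}, the functions $Q_t^zf$ and $Q_s^{z'}g$ are bounded in $L^\infty$ and in $\|\cdot\|_*$. Hence
\[
\Big(\frac\der{\der z_i}+\frac\der{\der z_i'}\Big)\int Q^z_tf\,Q_s^{z'}g\,dm=\int\der_i\big(Q^z_tf\,Q_s^{z'}g\big)\,dm+o(1)\to0 .
\]

By the Arzel\`a--Ascoli theorem, along a subsequence $\pi$ converges to a $C$-Lipschitz map on $Y$, and $p_t$ converges to a continuous symmetric kernel on $Y$. The limit kernel satisfies the semigroup law, has total mass one, and obeys \eqref{eq:gauss} for all $t>0$. We use the same notation on $Y$.

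In the limit, $\int Q^z_tf\,Q_s^{z'}g\,dm$ depends on $z,z'$ only through $z-z'$. Thus $Q_t^zQ_s^{z'}$ depends on them only through $z+z'$. When $z/t=z'/s$, this product equals $Q_{t+s}^{z+z'}$ by the semigroup law. Therefore, on $Y$,
\begin{equation}\label{eq:Q}
Q^z_tQ^{z'}_s=Q^{z+z'}_{t+s}\quad\text{for all }z,z'\in\R^k,\ s,t>0 .
\end{equation}

\emph{Construction of the action.} By \eqref{eq:Q} with $z'=0$, the function $Q_t^z1$ is independent of $t$. By \eqref{eq:gauss} it tends to one as $t\to\infty$. So $q_t^z(y,\cdot)m$ is a probability measure. Since
\[
q^z_t(y,y')\le\frac C{m(B(y,\sqrt t))}\exp\Big(-\frac{d(y,y')^2}{Ct}+\frac{C|z|\,d(y,y')}t\Big),
\]
these measures concentrate on a closed ball of center $y$ and radius $C|z|$ as $t\to0$. By \eqref{eq:Q}, any limit point $\nu^z_y$ satisfies
\begin{equation}\label{eq:nu}
\int q_s^{z'}(w,y')\,d\nu_y^z(w)=q_s^{z+z'}(y,y').
\end{equation}
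Integrate \eqref{eq:nu} against $f\in C_c(Y)$ and let $s\to0$. With $z'=0$ we find that $Q^z_sf(y)\to\int f\,d\nu^z_y$, so the limit point is unique. With $z'=-z$ we then find
\[
\int\nu_w^{-z}\,d\nu_y^z(w)=\delta_y .
\]
Hence $\nu_w^{-z}=\delta_y$ for some $w$. The same identity for $(w,-z)$ in place of $(y,z)$ now reads $\nu_y^z=\delta_w$. We define $\Phi_zy=w$. Then $d(y,\Phi_zy)\le C|z|$, and \eqref{eq:nu} becomes
\begin{equation}\label{eq:CM}
q_s^{z'}(\Phi_zy,y')=q_s^{z+z'}(y,y').
\end{equation}

\emph{Properties of the action.} Formula \eqref{eq:CM} gives $\Phi_{z'}\Phi_z=\Phi_{z+z'}$. Dividing it by its case $z'=0$, we get $\pi(\Phi_zy)=\pi(y)+z$, and so $|z|\le Cd(y,\Phi_zy)$. It also gives
\[
p_s(\Phi_zy,\Phi_zy')=q_s^z(y,\Phi_zy')=q_s^{-z}(\Phi_zy',y)=p_s(y,y').
\]
Letting $s\to0$ in \eqref{eq:gauss}, we obtain $d(\Phi_zy,\Phi_zy')\le Cd(y,y')$. For $f\in C_c(Y)$ we have $\int(P_sf)\circ\Phi_z\,dm=\int Q^z_sf\,dm=\int f\,dm$, so $\Phi_z$ preserves the measure.

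Finally, let $Z=\pi^{-1}(0)$. The map $(z,y)\mapsto\Phi_zy$ from $\R^k\times Z$ to $Y$ is Lipschitz, and so is its inverse $y\mapsto(\pi(y),\Phi_{-\pi(y)}y)$. The last assertion of the theorem follows from Proposition~\ref{pro:DL}.
\end{proof}

\subsection{Stable flows}
We turn to the Lagrangian side. The heat semigroup plays no role here, and the exponent $p$ in \eqref{eq:PI} may be any finite number.

\begin{Def}
A \emph{flow} of a bounded vector field $b$ is a Borel map $\Phi:[0,1]\times X\to X$ such that, for some constant $c$,
\[
\Phi_0=\mathrm{id},\qquad(\Phi_t)_\#m\le c\,m,\qquad d(\Phi_tx,\Phi_sx)\le c|t-s|,
\]
and such that for every Lipschitz $f$ and a.e.\ $x$ we have $f(\Phi_tx)-f(x)=\int_0^t(bf)(\Phi_sx)\,ds$ for all $t$. The flow is \emph{stable} if almost all of $X$ is covered by countably many Borel sets, on each of which the maps $\Phi_t$ are bi-Lipschitz, uniformly in $t$.
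\end{Def}

In $\R^n$, bounded $W^{1,q}$ fields with $q>1$ and bounded divergence have stable flows \cite{CDL}.

\begin{The}\label{thm:flows}
If a family of vector fields with stable flows spans on $A$, then $A$ is rectifiable.
\end{The}

\begin{proof}
It suffices to find, in every Borel set $K\subset A$ of positive measure, a subset of positive measure that embeds bi-Lipschitz in a Euclidean space. After shrinking $K$, we may assume that it is compact and lies in a chart $(U,\varphi)$ of dimension $n$. We may also assume that $b_1,\dots,b_n$ form a basis on $K$, and that their flows $\Phi^i_t$ are uniformly bi-Lipschitz on $K$. For $z\in[0,1]^n$ put
\[
\Psi(z,x)=\Phi^n_{z_n}\circ\dots\circ\Phi^1_{z_1}(x).
\]
Let $H$ be the set of $(z,x)\in[0,1]^n\times K$ such that $\Phi^i_{z_i}\circ\dots\circ\Phi^1_{z_1}(x)\in K$ for all $i$, and let $H_x$ denote its sections. On $H$ the map $\Psi$ is Lipschitz and, for some $L$,
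\begin{equation}\label{eq:inverse}
d(x,x')\le L\big(d(\Psi(z,x),\Psi(z',x'))+|z-z'|\big).
\end{equation}
Let $\Theta:\R^n\times X\to\R^n$ be a Lipschitz extension of $\varphi\circ\Psi|_H$.

\emph{Nondegeneracy.} If $h\in L^1_{\rm loc}$, then $h\circ\Psi(z,\cdot)\to h$ in $L^1(K)$ as $z\to0$. This is clear for continuous $h$, and the compression bound extends it to all $h$. We apply this to $1_K$ and to $b_i\varphi$. Let $\Lambda(x)$ be the invertible matrix with columns $b_i\varphi(x)$. Then, as $z\to0$,
\[
m\{x\in K:(z,x)\notin H\}\to0,\qquad\|\varphi\circ\Psi(z,\cdot)-\varphi-\Lambda z\|_{L^1(K)}=o(|z|).
\]
Average over the cube $I_\delta=[0,\delta]^n$. Along a suitable sequence $\delta\to0$, for a.e.\ $x\in K$ we have
\[
|I_\delta\setminus H_x|=o(\delta^n),\qquad\sup_{z\in I_\delta}|\Theta(z,x)-\varphi(x)-\Lambda(x)z|=o(\delta).
\]
Here we passed from the average to the supremum because $\Theta$ is Lipschitz. By Brouwer's theorem, $\Theta(I_\delta,x)$ contains a ball of radius comparable to $\delta$, so $\Theta(H_x,x)$ has positive measure. By the area formula, $\Theta(\cdot,x)$ has an invertible differential on a subset of $H_x$ of positive measure.

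It follows that there are an integer $l$ and a compact set $H'\subset H$, of positive product measure and diameter less than $1/l$, such that
\begin{equation}\label{eq:nondeg}
|\Theta(z',x)-\Theta(z,x)|\ge|z'-z|/l\quad\text{if }(z,x)\in H'\text{ and }|z'-z|\le1/l .
\end{equation}
Let $g_j=d(\cdot,y_j)$, where $\{y_j\}$ is dense in $X$. By the compression bound, we may also assume that all the $g_j$ are differentiable at every point of $\Psi(H')\subset U$.

\emph{Projection onto a level set of the chart.} By \eqref{eq:nondeg}, the image of $H'$ under $(z,x)\mapsto(\Theta(z,x),x)$ has positive measure. So for some $w\in\R^n$ the compact set
\[
K'=\{x:\ \Theta(z,x)=w\text{ for some }z\text{ with }(z,x)\in H'\}
\]
has positive measure. By \eqref{eq:nondeg}, the solution $z=\zeta(x)$ is unique, and $\zeta$ is Lipschitz on $K'$. Indeed,
\[
|\zeta(x')-\zeta(x)|\le l\,|\Theta(\zeta(x'),x)-\Theta(\zeta(x'),x')|.
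\]
The map $\sigma(x)=\Psi(\zeta(x),x)$ is therefore Lipschitz on $K'$, and $\varphi\circ\sigma=w$. Differentiability of $g_j$ at $\sigma(x)$ gives
\[
g_j(\sigma(x'))-g_j(\sigma(x))=o(d(x,x'))\quad\text{as }K'\ni x'\to x.
\]

Extend the functions $g_j\circ\sigma$ to functions $f_j$ on $X$ with a common Lipschitz constant $L'$. Then $\lip f_j=0$ at density points of $K'$. Telescoping the Poincar\'e inequality, we obtain for nearby $x,x'\in K'$, with $s=d(x,x')$,
\[
d(\sigma(x),\sigma(x'))=\sup_j|f_j(x)-f_j(x')|\le CL's\,\big(\omega(x,2s)+\omega(x',2s)\big),
\]
where
\[
\omega(x,s)=\sup_{r\le s}\Big(\frac{m(B(x,r)\setminus K')}{m(B(x,r))}\Big)^{1/p}.
\]
By Egorov's theorem, there is $K''\subset K'$ of positive measure and small diameter on which $d(\sigma(x),\sigma(x'))\le d(x,x')/2L$. Now \eqref{eq:inverse} gives $d(x,x')\le2L|\zeta(x)-\zeta(x')|$ on $K''$. So $\zeta$ is bi-Lipschitz there.
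\end{proof}

\section{The case of Carnot groups}\label{sec:carnot}

Let $\G$ be a Carnot group with Lie algebra $\cV_1\oplus\dots\oplus\cV_\iota$. We equip it with Haar measure and with the Carnot--Carath\'eodory distance for which a basis $X_1,\dots,X_n$ of $\cV_1$ is orthonormal. This is a PI space. By Pansu's theorem \cite{Pansu}, its Cheeger tangent bundle is the horizontal bundle, and $\Delta=\sum_iX_i^2$. Let $\mathcal Z$ be the intersection of $\cV_1$ with the center of the Lie algebra.

\begin{The}\label{thm:carnot}
For a.e.\ $x\in\G$ we have $E_x=\{V(x):V\in\mathcal Z\}$. In particular, every Sobolev vector field on $\G$ takes values in $\mathcal Z$, and on a Heisenberg group it vanishes almost everywhere.
\end{The}

\begin{proof}
Let $V\in\cV_1$. By left translation and dilation, $\kappa_V(x,r,\tau r^2)$ is independent of $x$ and $r$. If $V$ is central, its flow consists of left translations, so $V$ commutes with $P_t$ and $\kappa_V=0$.

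Conversely, let $\kappa_V=0$. Then $\cC^V_\tau f=0$ on $B(0,1)$ for all $\tau\le1$ and all smooth $f$ supported in that ball. Differentiating at $\tau=0$ gives $[V,\Delta]=0$ there. The principal symbol of this operator at the origin is
\[
2\sum_i\xi([V,X_i])\,\xi(X_i).
\]
We may take $\xi(X_i)=\delta_{ij}$ and choose $\xi$ freely on $\cV_2$. Hence $[V,X_j]=0$ for every $j$. Since $\cV_1$ generates the Lie algebra, $V$ is central. The last assertion follows from Proposition~\ref{pro:DL}.
\end{proof}

The subalgebra $\mathcal Z$ is commutative. Thus on a Carnot group the theory of \cite{AT} reaches only fields with values in a commutative horizontal subalgebra, the situation treated for Lipschitz coefficients in \cite[Section 4.2]{MT}.

\begin{Rem}
The exponent $1/2$ in Proposition~\ref{pro:DL} and Corollary~\ref{cor:sobolev} is optimal. On a Heisenberg group, $X_iP_t$ and, by duality, $P_tX_i$ have norm at most $t^{-1/2}$ on $L^2$. So the fields $X_i$ satisfy \eqref{eq:DL} with $\theta=1/2$, and they span. Yet $E_x=\{0\}$, so by Theorem~\ref{thm:main} no set of positive measure is rectifiable.
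\end{Rem}

\end{document}
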